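\documentclass{elsart}
\usepackage{latexsym}
\usepackage{amssymb}

\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Tr{\mathrm{Tr}}
\def\wt{\mathrm{wt}}
\def\cS{\mathcal S}
\def\cM{\mathcal M}
\def\cH{\mathcal H}

\begin{document}

\begin{frontmatter}
\title{Kloosterman sums over small affine subspaces of $GF(p^m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Weil's bound gives cancellation in a Kloosterman sum over an affine subspace of $\F_q$, $q=p^m$, only if the subspace has more than $\sqrt q$ elements. In this paper a power saving is proved for every affine subspace with at least $q^\delta$ elements. Here $\delta>0$ is arbitrary, $p$ is any fixed prime ($p=2$ included), and $m$ is prime or, more generally, has no small prime factors. The estimate is uniform under twists by polynomial phases of bounded degree, and for intervals it holds with no condition on the factors of $m$. It follows that field inversion is an affine extractor with exponentially small error at every positive entropy rate. The proof counts solutions by linear algebra and group homology.
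\end{abstract}
\end{frontmatter}

\section{Introduction}
Let $p$ be a prime, let $q=p^m$, let $\zeta=e^{2\pi i/p}$, and let $\Tr$ be the trace from $\F_q$ to $\F_p$. For $a\in\F_q^*$, an affine $\F_p$-subspace $A$ of $\F_q$, and a function $f:\F_q\to\F_p$, put
\[
	K(a,f;A)=\sum_{x\in A,\,x\ne0}\zeta^{\Tr(ax^{-1})+f(x)}.
\]
The choice $A=\F_q$, $f=\Tr$ gives the Kloosterman sum $K(a)$. For $p=2$ these complete sums give the weights in the dual of the Melas code. Their value set was found by Lachaud and Wolfmann~\cite{La-Wo}, and their residues modulo 24 by Charpin, Helleseth, and Zinoviev~\cite{chz} and by Moisio~\cite{Moisio}. The sums over a proper subspace $A$ give the weights of the restrictions of the same words to $A$. They measure how much of the additive structure of $A$ survives inversion.

For linear $f$, Weil's bound~\cite{Weil} gives $|K(a,f;A)|\le2\sqrt q$, which is trivial when $|A|\le\sqrt q$. For smaller sets, multilinear Kloosterman sums over intervals were estimated by Shparlinski and Zumalac\'arregui~\cite{Sh-Zu}, following Bourgain and Garaev~\cite{Bo-Ga}. Double sums of Kloosterman sums over subspaces were treated by Macourt and Shparlinski~\cite{Ma-Sh}, and polynomial sums over subspaces by DeVos and Gabizon~\cite{De-Ga} and Ostafe~\cite{Ostafe}. Sawin and Shusterman~\cite{Sa-Sh} came close to square-root cancellation in Kloosterman sums over short intervals in a polynomial ring, provided that the field of constants is large. We know of no earlier result giving cancellation in a single Kloosterman sum over an arbitrary subspace with fewer than $\sqrt q$ elements in fixed characteristic. In this paper we prove that for every $\delta>0$ there is a $c>0$ such that
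\[
	|K(a,f;A)|\le|A|\,q^{-c}\qquad\textrm{whenever }|A|\ge q^{\delta},
\]
provided that $f$ has bounded degree and that $m$ is large and has no small prime factors. Some condition on $m$ is needed because of subfields. In particular, inversion is an affine extractor at every positive entropy rate. The first explicit functions with this property over $\F_2$ were constructed by Bourgain~\cite{Bourgain}.

We bound the number of solutions of $\Tr(ax^{-1})+f(x)=y$ in $A$ by giving the monomials a degree and passing to leading terms. This principle goes back to Smolensky~\cite{Smolensky}. That it can give exponentially small errors, when the leading term is a sum over many independent blocks, was shown in~\cite{CHLLTV} and developed in~\cite{More}. Two ingredients are added here. The first is to write exponents with digits $1,\dots,p^L$ in place of $0,\dots,p^L-1$. Multiplication by $x^{-1}$ then has bounded degree, and by varying $L$ we can choose where its leading term acts. The second is a homological estimate showing that the linear equations of $A$ still cut the dimension by the expected factor.

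Section 2 contains the notation and the only property of subspaces that we use. In Section 3 we count the supports of the linearized polynomials vanishing on a subspace, and in Section 4 we prove the homological estimate. The number of solutions of $\Tr(ax^{-1})+f(x)=y$ is bounded in Section 5. Section 6 contains the main result (Theorem~\ref{t:main}) and its consequences.

\section{Preliminaries}
Subspaces of $\F_q$ are always $\F_p$-subspaces. A function $\F_q\to\F_p$ has \emph{degree at most $d$} if it is a polynomial of degree at most $d$ in the coordinates with respect to a basis over $\F_p$.

Let $\F$ be an algebraic closure of $\F_q$, and let $U$ be the $\F$-vector space with basis $X_i$, $i\in\Z/m\Z$. For $w=\sum w_iX_i\in U$ and $x\in\F_q$ put $w(x)=\sum w_ix^{p^i}$. For a subspace $V$ of $\F_q$ let
\[
	V^\circ=\{w\in U\mid w(v)=0\textrm{ for all }v\in V\}.
\]
A set $J\subseteq\Z/m\Z$ is \emph{independent for $V$} if no non-zero $w\in V^\circ$ has all of its non-zero coefficients in $J$. An \emph{arc of length $u$} is a set of $u$ consecutive residues modulo $m$.

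The non-vanishing of the Moore determinant, formed with any generator of the Galois group of $\F_q$ over $\F_p$, can be stated as follows.

\begin{prop}[see \cite{Go-Qu}]\label{p:moore}
If $\dim V=k$ and $\gcd(h,m)=1$, then every set $\{i,i+h,\dots,i+(k-1)h\}$ is independent for $V$. In particular, $\dim V^\circ=m-k$.
\end{prop}

Fix $0<\delta\le1$, and put
\begin{equation}\label{e:constants}
	R=\lceil4/\delta\rceil,\qquad\gamma_j=R^{-j-1},\qquad\epsilon=\gamma_2/8,\qquad s=6/\epsilon=48R^3.
\end{equation}
We call $V$ \emph{admissible} if $\dim V\ge\delta m$ and if, for each $j\le s$, every union of $j$ arcs of length at most $\gamma_jm$ is independent for $V$.

\begin{lem}\label{l:arcs}
If $m$ has no prime factor $\le R^s$, then every subspace of dimension at least $\delta m$ is admissible.
\end{lem}

\begin{pf}
Let the arcs begin at $i_1,\dots,i_j$. By Dirichlet's approximation theorem there is an $h$ with $1\le h\le R^j$ such that each $hi_l$ is congruent modulo $m$ to an integer of absolute value less than $m/R$. Multiplication by $h$ then maps all of the arcs into the interval $(-m/R,\,2m/R-1)$ modulo $m$. This interval contains at most $3m/R\le\dim V$ integers. Since $\gcd(h,m)=1$, Proposition~\ref{p:moore} applies with the difference $h^{-1}$.\qed
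\end{pf}

\begin{lem}\label{l:intervals}
Let $\F_q=\F_{p^e}(\theta)$ and $\delta m\le h\le m/e$. Then the span $V$ of $1,\theta,\dots,\theta^{h-1}$ over $\F_{p^e}$ is admissible.
\end{lem}

\begin{pf}
If $w\in V^\circ$, then $\sum_iw_i\alpha^{p^i}\theta^{jp^i}=0$ for all $\alpha\in\F_{p^e}$ and $0\le j<h$. The automorphisms of $\F_{p^e}$ are linearly independent, so $\sum w_i\theta^{jp^i}=0$ when $i$ runs over any one residue class modulo $e$. Within a class the elements $\theta^{p^i}$ are distinct. By Vandermonde's determinant, every set of at most $h$ positions is therefore independent. It remains to note that $j\gamma_j\le\delta$.\qed
\end{pf}

We now fix the remaining parameters. Let $d\ge1$. Choose a positive integer $g$ with $1+p^{2-g}\le p^{\epsilon/2}$, and let $\gamma=\min(\gamma_s,1/(2g))$. Throughout the paper $L$ is a multiple of $1/\epsilon$ which is large in terms of $p,\delta,d$, and $m$ is large in terms of $p,\delta,d,L$. Put
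\[
	t=\lfloor p^{-4L}m\rfloor,\qquad n=\Big\lfloor\frac{\gamma m}{4(L+1)}\Big\rfloor.
\]

We cut $0,1,\dots,m-1$ into consecutive \emph{blocks}. The blocks $1,\dots,2n$ have length $L+1$ and are called \emph{long}. All other blocks are called \emph{short}. The block $2n+1$ has length between $1$ and $L$, chosen so that the remaining positions split into blocks of length $L$. Let $E$ be the set of these remaining blocks, and let $I$ be the union of the first $2n+1$ blocks. Thus $I$ is an arc of length $\ell\le\gamma m$, and $m=\ell+L|E|$.

For $S\subseteq E$ let $U_S$ be the span of the $X_i$ with $i$ in a block of $S$. The \emph{support} of $w\in U_E$ is the smallest $S$ with $w\in U_S$. For a subspace $W$ of $U_E$ let $\cS(W)$ be the set of the supports of its elements, and put
\[
	\nu_W(S)=\dim(W\cap U_S),\qquad
	\Delta(W)=\sum_{S\in\cS(W),\,S\ne\emptyset}p^{\nu_W(S)-(1-2\epsilon)L|S|}.
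\]
For $b\notin S$, the increment $\nu_W(S\cup\{b\})-\nu_W(S)$ is the dimension of the projection of $W\cap U_{S\cup\{b\}}$ to $U_{\{b\}}$. Hence it lies between $0$ and $L$, and it is non-decreasing in $S$.

Finally, let $W_V$ be the image of $V^\circ$ under the coordinate projection $U\to U_E$. If $I$ is independent for $V$, then $V^\circ\to W_V$ is an isomorphism. This is the case whenever $V$ contains an admissible subspace.

\section{Supports of linearized polynomials vanishing on a subspace}

The space $V^\circ$ may contain elements with few non-zero coefficients. The aim of this section is to show that their total effect becomes negligible after a slight enlargement of $V$.

\begin{thm}\label{t:enlarge}
Every admissible subspace $V$ is contained in a subspace $V'$ with $\dim V'\le\dim V+t$ and $\Delta(W_{V'})\le p^{-t-\epsilon t/4}$.
\end{thm}

We need three lemmas. In this section $V$ is admissible and $\nu=\nu_{W_V}$.

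\begin{lem}\label{l:rate}
For every $S\subseteq E$ we have $\nu(S)\le(1-4\epsilon)L|S|$.
\end{lem}

\begin{pf}
By averaging, some arc $J$ of length $\lfloor\gamma_2m\rfloor$ contains a proportion at least $\gamma_2/2=4\epsilon$ of the $L|S|$ positions covered by $S$. Since $I\cup J$ is independent, an element of $W_V\cap U_S$ is determined by its coefficients outside $J$.\qed
\end{pf}

\begin{lem}\label{l:deletion}
For every subspace $W$ of $U_E$ and every $0<z<1$,
\[
	\sum_{S\in\cS(W)}z^{|S|}\le(1-z)^{-\dim W}.
\]
\end{lem}

\begin{pf}
We use induction on the number of blocks. Let $r=\dim W$. The case $r=0$ is clear, so let $b$ be a block belonging to some support. The supports not containing $b$ are those of a proper subspace of $W$. If $b$ is removed from a support containing it, we get a support of the projection of $W$ to $U_{E\setminus\{b\}}$. Hence the sum is at most $(1-z)^{1-r}+z(1-z)^{-r}=(1-z)^{-r}$.\qed
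\end{pf}

The next lemma compares supports with a random set, an idea used for sunflowers in~\cite{ALWZ}.

\begin{lem}\label{l:supports}
We have
\[
	\sum_{S\in\cS(W_V)}p^{-\epsilon L|S|}\le2^{p^{-5L}m}.
\]
\end{lem}

\begin{pf}
Let $\Omega$ be a random subset of $E$ containing each block independently with probability $\rho=4Lp^{-\epsilon L}<1$. Split $E$ into $r\le3/\gamma_s$ runs $J_1,\dots,J_r$ of consecutive blocks, each covering at most $\gamma_sm$ positions. Let $J$ be a union of at most $s-1$ runs. Then $\nu(J)=0$, since $V$ is admissible.

Add the blocks of $\Omega\setminus J$ to $J$ in their natural order. A block $b\in J_u$ contributes to $\nu$ only if $b\in\Omega$. Its contribution is then at most the increment it would give if all the earlier blocks of $J_u$ were present. This larger increment is independent of the event $b\in\Omega$, and its sum over $b\in J_u$ is at most $\nu(\Omega\cup J\cup J_u)$. Therefore
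\[
	\E\,\nu(\Omega\cup J)\le\rho\sum_{u=1}^r\E\,\nu(\Omega\cup J\cup J_u).
\]
Starting from $J=\emptyset$ and applying this $s$ times, we get
\begin{equation}\label{e:nullity}
	\E\,\nu(\Omega)\le(\rho r)^sm=(4Lr)^sp^{-6L}m\le p^{-5L}m.
\end{equation}

Now apply Lemma~\ref{l:deletion} to $W_V\cap U_\Omega$ with $z=1/L$, and take expectations. Using $\nu(\Omega\cup S)\le\nu(\Omega)+L|S|$ and Jensen's inequality, we obtain
\begin{eqnarray*}
	1&\ge&\sum_{S\in\cS(W_V)}(z\rho)^{|S|}\,\E\,(1-z)^{\nu(\Omega\cup S)}\\
	&\ge&(1-z)^{\E\,\nu(\Omega)}\sum_{S\in\cS(W_V)}\big(z\rho(1-z)^L\big)^{|S|}.
\end{eqnarray*}
Here $z\rho(1-z)^L\ge p^{-\epsilon L}$ and $1-z\ge1/2$, so~(\ref{e:nullity}) gives the claim.\qed
\end{pf}

\begin{pf*}{Proof of Theorem~\ref{t:enlarge}.}
Let $V'$ be spanned by $V$ and independent uniformly random elements $v_1,\dots,v_t$ of $\F_q$, and write $\nu'=\nu_{W_{V'}}$. We claim that for every $S\subseteq E$
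\begin{equation}\label{e:moment}
	\E\big(p^{\nu'(S)}\,1_{\nu'(S)>0}\big)\le p^{\nu(S)+\epsilon L|S|-t-\epsilon t/2}.
\end{equation}
If $L|S|>m/(2g)$, then $\epsilon L|S|\ge2t$, and~(\ref{e:moment}) follows from $\nu'(S)\le\nu(S)$.

Assume $L|S|\le m/(2g)$. Let $N_j$ be the space of those $w\in V^\circ$ which project into $U_S$ and vanish at $v_1,\dots,v_j$. Thus $\dim N_0=\nu(S)$ and $\dim N_t=\nu'(S)$. A non-zero $w\in N_0$ has at most $m/g$ non-zero coefficients, so they lie in an arc of length $m-g+1$. By Proposition~\ref{p:moore} the kernel of $w$ in $\F_q$ has dimension at most $m-g$. Hence, given $v_1,\dots,v_{j-1}$, the event $N_j=N_{j-1}\ne0$ has probability at most $p^{-g}$. If $F$ is the number of $j$ for which it occurs, then
\[
	\E\,p^{2F}\le(1+p^{2-g})^t\le p^{\epsilon t/2}.
\]
When $\nu'(S)>0$ we have $\nu'(S)=\nu(S)-t+F$, and so
\[
	p^{\nu'(S)}\le p^{(1+\epsilon)\nu'(S)}\le p^{(1+\epsilon)(\nu(S)-t)}p^{2F}.
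\]
Since $\nu(S)\le L|S|$, this proves~(\ref{e:moment}).

A non-empty $S\in\cS(W_{V'})$ belongs to $\cS(W_V)$ and has $\nu'(S)>0$. By~(\ref{e:moment}) and Lemmas~\ref{l:rate} and~\ref{l:supports},
\[
	\E\,\Delta(W_{V'})\le p^{-t-\epsilon t/2}\sum_{S\in\cS(W_V)}p^{\nu(S)-(1-3\epsilon)L|S|}
	\le p^{-t-\epsilon t/2}\,2^{p^{-5L}m}.
\]
This is at most $p^{-t-\epsilon t/4}$, so some choice of $v_1,\dots,v_t$ works.\qed
\end{pf*}

\section{The dimension of $M_D/WM_D$}

Let $\Lambda=\F[X_i:i\notin I]/(X_i^p:i\notin I)$. We say that a monomial \emph{misses} a block if it contains no variable from that block. For $D\subseteq E$ let $M_D$ be the span in $\Lambda/(U_D)$ of the monomials which miss exactly the blocks in $D$. This is a $\Lambda$-module, and
\begin{equation}\label{e:dimM}
	\dim M_D=(p^L-1)^{|E|-|D|}.
\end{equation}
It is a product of ideals generated by linear forms. For such products in polynomial rings see Conca and Herzog~\cite{Co-He}. The main result of this section is the following.

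\begin{thm}\label{t:dimension}
For every subspace $W$ of $U_E$,
\[
	\sum_{D\subseteq E}\dim M_D/WM_D\le p^{L|E|-\dim W}\big(1+\Delta(W)\big).
\]
\end{thm}

We use standard facts on the homology of finite groups, for which we refer to~\cite[Chapters VI and VII]{Brown}. Let $w_1,\dots,w_r$ be a basis of $W$. The subalgebra $\Lambda(W)$ of $\Lambda$ generated by $W$ is $\F[w_1,\dots,w_r]/(w_1^p,\dots,w_r^p)$. It is the group algebra of the group $G\cong(\Z/p\Z)^r$ generated by the elements $1+w_j$. If $W\cap U_S=0$, then a linear change of variables shows that $\Lambda/(U_S)$ is free over $\Lambda(W)$.

For a finite-dimensional $\Lambda$-module $M$ put
\[
	h_i(M)=\dim H_i(G,M)=\dim\mathrm{Tor}_i^{\Lambda(W)}(\F,M),\qquad
	H(W,M)=\sum_{i\ge0}h_i(M)L^{-i}.
\]
Then $h_0(M)=\dim M/WM$, and each $h_i$ is subadditive with respect to filtrations of $M$. Every homology group of $\Z/p\Z$ has dimension at most that of the coefficient module. So if $W'\subseteq W$ has codimension $u$, then $u$ applications of the Hochschild--Serre spectral sequence give
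\begin{equation}\label{e:restrict}
	H(W,M)\le(1-1/L)^{-u}H(W',M)\le4^{u/L}H(W',M).
\end{equation}
In particular, $H(W,M)$ is finite.

Let $\hat h_i$ denote the dimensions of the Tate homology groups. They vanish on free modules, and $\hat h_i=h_i$ for $i\ge1$. The difference $h_0(M)-\hat h_0(M)$ is the rank on $M$ of the norm element $\prod_jw_j^{p-1}$. This element spans the socle of $\Lambda(W)$, so vectors with linearly independent images under it are a basis of a free submodule. Hence
\begin{equation}\label{e:tate}
	H(W,M)\le p^{-\dim W}\dim M+\sum_{i\ge0}\hat h_i(M)L^{-i}.
\end{equation}

For $P\subseteq E$ let $\sigma_W(P)$ be the union of the supports of the elements of $W\cap U_P$. Since $\F$ is infinite, $\sigma_W(P)\in\cS(W)$.

\begin{lem}\label{l:complex}
If $W\cap U_D=0$, then
\[
	H(W,M_D)\le p^{-\dim W}\dim M_D+\sum_P(2L)^{|P\setminus D|}H(W,M_P),
\]
where $P$ runs over the sets with $D\subsetneq P\subseteq E$ and $P\setminus D\subseteq\sigma_W(P)$.
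\end{lem}

\begin{pf}
Call $S$ \emph{good} if $D\subseteq S\subseteq E$ and $W\cap U_S=0$. The sets $S\setminus D$ with $S$ good form a simplicial complex. Put
\[
	C^j=\bigoplus_{S\ \mathrm{good},\ |S\setminus D|=j}\Lambda/(U_S).
\]
The natural surjections, with the usual simplicial signs, make this a bounded cochain complex of $\Lambda$-modules. Its terms are free over $\Lambda(W)$. Let $Z^j$ be the module of cocycles, let $B^j$ be the module of coboundaries for $j\ge1$, and let $B^0=M_D\subseteq Z^0$. Put $\cH^j=Z^j/B^j$. The exact sequences
\[
	0\to B^j\to Z^j\to\cH^j\to0,\qquad0\to Z^j\to C^j\to B^{j+1}\to0
\]
give $\hat h_i(B^j)\le\hat h_{i+1}(\cH^j)+\hat h_{i+1}(B^{j+1})$. By iteration,
\begin{equation}\label{e:shift}
	\hat h_i(M_D)\le\sum_{j\ge0}h_{i+j+1}(\cH^j)\qquad(i\ge0).
\end{equation}

As a complex of vector spaces, $C$ is a direct sum over the monomials. Consider a monomial which misses exactly the blocks in $P\supseteq D$. Its summand is the cochain complex $C_P$ whose basis is the set of good $S\subseteq P$. Multiplication by a variable can only shrink $P$. Filtering by $|P|$, we see that $\cH^j$ has a filtration by $\Lambda$-submodules whose quotients are direct sums of the modules $M_P\otimes H^j(C_P)$, with each $P\supsetneq D$ occurring once. The term $P=D$ has been removed by the choice of $B^0$.

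If some $b\in P\setminus D$ is not in $\sigma_W(P)$, then adding $b$ to a good subset of $P$ keeps it good. In this case $C_P$ is the augmented cochain complex of a cone, and is exact. For the other $P$, the set $P$ itself is not good. So $C_P$ lies in degrees $j\le|P\setminus D|-1$, and its total dimension is at most $2^{|P\setminus D|}$. Now multiply~(\ref{e:shift}) by $L^{-i}$, sum over $i$, and use~(\ref{e:tate}).\qed
\end{pf}

\begin{pf*}{Proof of Theorem~\ref{t:dimension}.}
Write $\nu=\nu_W$ and $\sigma=\sigma_W$. Choose subspaces $W=W_0\supseteq W_1\supseteq\cdots$, each of codimension one in the preceding one until $0$ is reached, such that
\[
	W_u\cap U_S=0\quad\Longleftrightarrow\quad\nu(S)\le u.
\]
This is possible: as $\F$ is infinite, at each step there is a hyperplane of $W_u$ containing none of the non-zero spaces $W_u\cap U_S$. Put
\[
	\kappa(D)=|\sigma(D)|,\qquad\tau(D)=\nu(D)+\epsilon L\kappa(D),
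\]
\[
	y(D)=p^{\dim W-L|E|}H(W_{\tau(D)},M_D),\qquad\mu(D)=p^{-L|E|}\dim M_D.
\]
Since $\dim M_D/WM_D\le H(W_{\tau(D)},M_D)$, it suffices to prove $\sum_Dy(D)\le1+\Delta(W)$.

Apply Lemma~\ref{l:complex} to $W_{\tau(D)}$ and $D$. Each $P$ in the resulting sum satisfies $P\setminus D\subseteq\sigma(P)$ and $\nu(P)>\tau(D)$. The first condition gives $\kappa(P)\ge\kappa(D)+|P\setminus D|$. The second gives $|P\setminus D|>\epsilon\kappa(D)$, because $\nu(P)\le\nu(D)+L|P\setminus D|$. Thus
\begin{equation}\label{e:growth}
	D\subseteq P,\qquad P\setminus D\subseteq\sigma(P),\qquad\kappa(P)>(1+\epsilon)\kappa(D).
\end{equation}
Moreover, $\tau(D)\le\tau(P)\le2L\kappa(P)$. By~(\ref{e:restrict}), replacing $W_{\tau(D)}$ with $W_{\tau(P)}$ therefore costs a factor of at most $16^{\kappa(P)}$. We obtain
\[
	y(D)\le p^{\tau(D)}\mu(D)+\sum_P(32L)^{\kappa(P)}y(P),
\]
where $P$ runs over the sets satisfying~(\ref{e:growth}).

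Let $\xi=p^{\epsilon L}$. Multiply the last inequality by $\xi^{\kappa(D)}$ and sum over $D$. For a given $P$ at most $2^{\kappa(P)}$ sets $D$ satisfy~(\ref{e:growth}), and none does if $\kappa(P)=0$. As $L$ is large, $64L\,\xi^{1/(1+\epsilon)}\le\xi/2$. Hence
\[
	\sum_D\xi^{\kappa(D)}y(D)\le\sum_D\mu(D)\,p^{\nu(D)+2\epsilon L\kappa(D)}
	+\frac12\sum_{\kappa(P)\ge1}\xi^{\kappa(P)}y(P).
\]
Since $\xi\ge2$, it follows that $\sum_Dy(D)$ is at most the first sum on the right.

By~(\ref{e:dimM}), $\mu$ is the distribution of a random set containing each block independently with probability $p^{-L}$. If $\sigma(D)=S$, then $S\subseteq D$ and $\nu(D)=\nu(S)$. The first sum on the right is therefore at most
\[
	\sum_{S\in\cS(W)}p^{-L|S|}p^{\nu(S)+2\epsilon L|S|}=1+\Delta(W),
\]
as required.\qed
\end{pf*}

\section{The equation $\Tr(ax^{-1})+f(x)=y$}

Put $\eta=2\exp(-p^{-3L}m)$. This section is devoted to the following bound.

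\begin{thm}\label{t:count}
Let $V$ be a subspace for which $I$ is independent. Let $x_0\in\F_q$, $a\in\F_q^*$, $y\in\F_p$, and let $f$ have degree at most $d$. Then the set $Z$ of non-zero solutions $x\in x_0+V$ of
\[
	\Tr(ax^{-1})+f(x)=y
\]
satisfies
\[
	|Z|\le|V|\Big(\frac1p+\eta\Big)\big(1+\Delta(W_V)\big)+p^\ell.
\]
\end{thm}

\subsection{Words and their degrees}

Let $i_b$ be the first position of the block $b$, let $L_b$ be its length, and put $q_b=p^{L_b}$. A \emph{word} is a tuple $e=(e_b)$, indexed by all the blocks, with
\[
	1\le e_b\le q_b.
\]
The block $b$ is \emph{full} in $e$ if $e_b=q_b$. Let $\cM$ be the $\F$-vector space with the words as a basis. We evaluate a word at $x\in\F_q^*$ by
\[
	e(x)=\prod_bx^{e_bp^{i_b}},
\]
and extend linearly to $\cM$. The exponents $\sum_be_bp^{i_b}$ run over $q$ consecutive integers, so every function $\F_q^*\to\F$ arises in this way.

Let $i=i_b+j$ with $0\le j<L_b$. We define linear operators $T_i^+$ and $T_i^-$ on $\cM$, reading the blocks cyclically. To get $T_i^+e$, add $p^j$ to $e_b$. Whenever the entry of a block $b'$ exceeds $q_{b'}$, subtract $q_{b'}$ from it and add $1$ to the next entry. To get $T_i^-e$, subtract $p^j$ from $e_b$. Whenever the entry of a block $b'$ is not positive, add $q_{b'}$ to it and subtract $1$ from the next entry. Both processes stop at the latest on returning to $b$. Since $x^q=x$, we have
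\begin{equation}\label{e:multiply}
	(T_i^\pm e)(x)=x^{\pm p^i}e(x).
\end{equation}

Let $\wt$ denote the sum of the digits in base $p$. The reason for our choice of digits is that $\wt(1)=\wt(q_b)$, so that a carry or a borrow passing through a block does not change its digit sum. Put
\[
	\omega(e)=\sum_b\wt(e_b),\qquad\omega_E(e)=\sum_{b\in E}\wt(e_b).
\]
Let $\phi(e)$ be the number of full short blocks. Let $\psi(e)$ be the number of full long blocks, those with an even index being counted twice. We grade $\cM$ by
\[
	\deg e=\big(\omega(e),\,\phi(e),\,\omega_E(e),\,-\psi(e)\big)\in\Z^4,
\]
and order $\Z^4$ lexicographically. An operator has \emph{degree at most $\lambda$} if it maps each word $e$ to a combination of words of degree at most $\deg e+\lambda$. Its \emph{part of degree $\lambda$} keeps only the words of degree exactly $\deg e+\lambda$.

Splitting a word into its first $2n+1$ entries and its entries in $E$ gives $\cM=\cM_I\otimes\cM_E$. We identify $\cM_E$ with $\bigoplus_DM_D$. A word whose set of full blocks in $E$ is $D$ corresponds to the monomial of $M_D$ whose exponents are the base $p$ digits of the entries in $E\setminus D$.

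\begin{lem}\label{l:plus}
The operator $T_i^+$ has degree at most $(1,0,1,0)$. Its part of this degree is $0$ if $i\in I$, and $1\otimes X_i$ if $i\notin I$.
\end{lem}

\begin{pf}
Let $i=i_b+j$. A carry leaving $b$ turns some full entries into $1$, and then adds $1$ to an entry which is not full. It therefore raises $\omega$ by at most $1$. If it does raise $\omega$, the last entry gets digit sum at least $2$ and so does not become full. There are three cases.

If $e_b<q_b$ and the $j$th digit of $e_b$ is less than $p-1$, then this digit increases by one and nothing else changes. The degree changes by $(1,0,1,0)$ if $b\in E$, and by $(1,0,0,0)$ otherwise.

If $e_b<q_b$ and the $j$th digit equals $p-1$, then $\wt(e_b+p^j)\le\wt(e_b)$. If there is a carry, the subtraction of $q_b$ lowers the digit sum by a further $1$. So $\omega$ does not increase.

If $e_b=q_b$, then $e_b$ becomes $p^j$, which has the same digit sum, and there is a carry. Suppose that $\omega$ increases. Then no block becomes full. If a short block ceases to be full, then $\phi$ decreases. Otherwise $b$ is long and the carry stops at or before the block $2n+1$, so that $\phi$ and $\omega_E$ are unchanged. Either way the degree changes by less than $(1,0,1,0)$.

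Only the first case with $b\in E$ contributes to the part of degree $(1,0,1,0)$, and it gives the action of $X_i$ on $\bigoplus_DM_D$.\qed
\end{pf}

Let $Q=p^{L+1}$. For $1\le u\le n$ let $Y_u$ be the operator on $\cM_I$ which changes the entries $(e_{2u-1},e_{2u})$ by the rule
\[
	(h,\,Q)\mapsto(Q-p+h,\,Q-1),\qquad1\le h\le p-1,
\]
and kills the words in which these two entries have any other values. Put
\[
	Y=\sum_{u=1}^na_uY_u,\qquad a_u=a^{p^{i_{2u-1}+1}}\ne0,\qquad k_0=(p-1)(2L+1)-1.
\]
Let $\cM'$ be the span of the words whose entries in $E$ are not all equal to $1$. It has codimension $p^\ell$ in $\cM$.

\begin{lem}\label{l:minus}
On $\cM'$ the operator $\sum_ia^{p^i}T_i^-$ has degree at most $(k_0,0,0,2)$, and its part of this degree is $Y\otimes1$.
\end{lem}

\begin{pf}
Let $i=i_b+j$. If $e_b>p^j$, then only $e_b$ changes, and $\omega$ increases by at most $(p-1)L_b-1<k_0$.

Assume $e_b\le p^j$, so that there is a borrow. The digit sum in the block $b$ is unchanged if $e_b=p^j$, and increases by $(p-1)(L_b-j)$ if $e_b<p^j$. In the latter case $j\ge1$. The increase is thus at most $(p-1)L$, with equality exactly when $b$ is long, $j=1$, and $e_b<p$. The borrow then turns some entries equal to $1$ into full ones, which does not change $\omega$. Finally it subtracts $1$ from an entry greater than $1$, say in the block $b'$. This raises the digit sum by at most $(p-1)(L+1)-1$, with equality exactly when $b'$ is long and full.

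So $\omega$ increases by at most $k_0$. Assume equality. By the definition of $\cM'$ the borrow cannot pass through all of $E$, and hence $b<b'\le2n$. Then $\phi$ and $\omega_E$ are unchanged. The block $b'$ ceases to be full, the blocks strictly between $b$ and $b'$ become full, and $b$ is full neither before nor after. Therefore $-\psi$ increases by at most $2$, with equality exactly when $b'=b+1$ is even. These are the terms of $Y$.\qed
\end{pf}

\subsection{The number of solutions}

\begin{lem}\label{l:jordan}
We have $\dim\cM_I/Y\cM_I\le p^\ell(1/p+\eta)$.
\end{lem}

\begin{pf}
The operator $a_uY_u$ acts on its own tensor factor, of dimension $Q^2$. There it has $p-1$ Jordan blocks of size $2$, and all the others have size $1$. Hence $\cM_I$ is a direct sum of spaces
\[
	N_r=\F[y_1,\dots,y_r]/(y_1^2,\dots,y_r^2),
\]
on which $Y$ acts as $y_1+\cdots+y_r$. If the summands are weighted by their dimensions, then $r$ has the binomial distribution with parameters $n$ and $\vartheta=2(p-1)Q^{-2}$.

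We have $Y^p=0$. On $N_{p-1}$ we have $Y^{p-1}=(p-1)!\,y_1\cdots y_{p-1}\ne0$. So Jordan blocks of size $p$ make up a proportion at least $2^{-p}$ of its dimension. The tensor product of a free $\F[Y]/(Y^p)$-module with any other module is free, $Y$ acting as $Y\otimes1+1\otimes Y$. Grouping the variables $p-1$ at a time, we see that the Jordan blocks of size less than $p$ make up a proportion at most
\[
	(1-2^{-p})^{\lfloor r/(p-1)\rfloor}\le2(1-\beta)^r
\]
of the dimension of $N_r$, where $1-\beta=(1-2^{-p})^{1/p}$. In $\cM_I$ their proportion is therefore at most $2(1-\beta\vartheta)^n$. This is at most $\eta$, since $\beta\vartheta n\ge p^{-3L}m$ for large $L$ and $m$. The dimension of $\cM_I/Y\cM_I$ is the number of Jordan blocks, and the lemma follows.\qed
\end{pf}

\begin{pf*}{Proof of Theorem~\ref{t:count}.}
Let $\mathcal R$ be the space of the elements of $\cM$ vanishing on $Z$. It has codimension $|Z|$. So has the space $\mathcal R_0$ spanned by the homogeneous components of highest degree of the non-zero elements of $\mathcal R$.

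For $w\in V^\circ$ the operator $\sum_iw_iT_i^+-w(x_0)$ maps $\cM$ into $\mathcal R$, by~(\ref{e:multiply}). Lemma~\ref{l:plus} now shows that $\mathcal R_0$ contains $\cM_I\otimes W_V\cM_E$.

Every coordinate function on $\F_q$ is a linear combination of the functions $x^{p^i}$. Hence $f(x)=\tilde f(x,x^p,\dots,x^{p^{m-1}})$ for a polynomial $\tilde f$ of degree at most $d$. The operator
\[
	\sum_ia^{p^i}T_i^-+\tilde f(T_0^+,\dots,T_{m-1}^+)-y
\]
also maps $\cM$ into $\mathcal R$. Here the factors in each monomial of $\tilde f$ may be taken in any fixed order. The last two terms raise $\omega$ by at most $d<k_0$. By Lemma~\ref{l:minus}, $\mathcal R_0$ contains $(Y\otimes1)\cM'$, which has codimension at most $p^\ell$ in $Y\cM_I\otimes\cM_E$. Consequently
\[
	|Z|\le\dim(\cM_I/Y\cM_I)\sum_{D\subseteq E}\dim(M_D/W_VM_D)+p^\ell.
\]
We conclude by Lemma~\ref{l:jordan} and Theorem~\ref{t:dimension}, since $\ell+L|E|-\dim W_V=\dim V$.\qed
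\end{pf*}

\section{The estimation of $K(a,f;A)$}

We can now prove the main result. Recall that $R$ and $s$, given by~(\ref{e:constants}), depend only on $\delta$.

\begin{thm}\label{t:main}
Let $p$ be a prime, $0<\delta\le1$, and $d\ge1$. There are constants $c>0$ and $m_0$, depending only on $p,\delta,d$, with the following property. Let $m\ge m_0$ have no prime factor $\le R^s$, and let $q=p^m$. Then
\[
	\bigg|\sum_{x\in A,\,x\ne0}\zeta^{\Tr(ax^{-1})+f(x)}\bigg|\le|A|\,q^{-c}
\]
for every affine subspace $A$ of $\F_q$ with $|A|\ge q^\delta$, every $a\in\F_q^*$, and every $f:\F_q\to\F_p$ of degree at most $d$.

The same bound holds for all $m\ge m_0$ if $A$ is a coset of an admissible subspace.
\end{thm}

\begin{pf}
By Lemma~\ref{l:arcs} it is enough to prove the last statement. Let $A=x_0+V$ with $V$ admissible, take $V'$ from Theorem~\ref{t:enlarge}, and let $A'=x_0+V'$. By the orthogonality of characters, $K(a,f;A)$ is the average of the sums $K(a,f';A')$ with $f'(x)=f(x)+\lambda(x-x_0)$. Here $\lambda$ runs over the linear forms on $\F_q$ vanishing on $V$. Each $f'$ has degree at most $d$, so it suffices to bound $|K(a,f';A')|$ by $|A|q^{-c}$.

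Let $n_y$ be the number of non-zero $x\in A'$ with $\Tr(ax^{-1})+f'(x)=y$, and let $\Delta=\Delta(W_{V'})\le1$. By Theorem~\ref{t:count}, every $n_y$ is at most
\[
	B=|A'|(1/p+\eta)(1+\Delta)+p^\ell.
\]
Since $\sum_y\zeta^y=0$ and $\sum_yn_y\ge|A'|-1$, we get
\[
	|K(a,f';A')|\le\sum_{y\in\F_p}(B-n_y)\le|A'|(2p\eta+\Delta)+p^{\ell+1}+1.
\]
Now $|A'|\le p^t|A|$, $\Delta\le p^{-t-\epsilon t/4}$, and $\ell\le\delta m/2$. Therefore
\[
	\frac{|K(a,f';A')|}{|A|}\le4p^{t+1}\exp(-p^{-3L}m)+p^{-\epsilon t/4}+2p\,q^{-\delta/2}.
\]
As $t=\lfloor p^{-4L}m\rfloor$, the right side is at most $q^{-c}$ for large $m$, with $c=\epsilon p^{-4L}/5$.\qed
\end{pf}

\begin{exmp}\label{ex:subfield}
Assume that $m$ has a prime factor $r\le1/\delta$. Let $A$ be the subfield with $q^{1/r}\ge q^\delta$ elements, and let $a\ne0$ have trace zero over $A$. Then $\Tr(ax^{-1})=0$ for all non-zero $x\in A$, and $K(a,0;A)=|A|-1$. So the condition on $m$ in Theorem~\ref{t:main} cannot be dropped.
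\end{exmp}

\subsection{Intervals}

For intervals no condition on the factors of $m$ is needed. Lemma~\ref{l:intervals} and Theorem~\ref{t:main}, applied with $\delta/e$ in place of $\delta$, give the following.

\begin{cor}
Fix $p$, $e$, $d$, and $0<\delta\le1$. There is a $c>0$ with the following property. Let $\pi\in\F_{p^e}[T]$ be irreducible of sufficiently large degree, and let $\F_q=\F_{p^e}[T]/(\pi)$. Let $A$ be the image in $\F_q$ of an interval $\{F+G\mid\deg G<h\}$, where $F$ is arbitrary and $\delta\deg\pi\le h\le\deg\pi$. Then $|K(a,f;A)|\le|A|q^{-c}$ for all $a\in\F_q^*$ and all $f$ of degree at most $d$.
\end{cor}

\subsection{Inverses of subspaces and averages of $K(a)$}

In this subsection $m\ge m_0$ has no prime factor $\le R^s$, and $c\le\delta$ is the constant of Theorem~\ref{t:main} for $d=1$.

\begin{cor}\label{c:extractor}
Let $A$ be an affine subspace with $|A|\ge q^\delta$, and let $\lambda:\F_q\to\F_p^r$ be a surjective linear map. Then for every $y\in\F_p^r$
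\[
	\Big|\#\{x\in A\mid x\ne0,\ \lambda(x^{-1})=y\}-p^{-r}|A|\Big|\le|A|\,q^{-c}.
\]
\end{cor}

\begin{pf}
Expand the condition $\lambda(x^{-1})=y$ in the characters of $\F_p^r$. The trivial character contributes $p^{-r}|A|$ with an error of at most $p^{-r}$. Each of the others contributes at most $p^{-r}|A|q^{-c}$ in absolute value, by Theorem~\ref{t:main}. Since $|A|q^{-c}\ge1$, the claim follows.\qed
\end{pf}

With $r=\lfloor cm/2\rfloor$, Corollary~\ref{c:extractor} says that $x\mapsto\lambda(x^{q-2})$ is an affine extractor for the entropy rate $\delta$. Its output length is linear in $m$, and its error is $O(q^{-c/2})$.

\begin{cor}\label{c:complete}
Let $B$ be an affine subspace with $|B|\le q^{1-\delta}$, and put $K(0)=-1$. Then
\[
	\Big|\sum_{a\in B}K(a)\Big|\le q^{1-c}.
\]
\end{cor}

\begin{pf}
Write $B=a_0+B_0$, and let $A$ be the orthogonal complement of $B_0$ for the trace form. Thus $|A||B|=q$. Since $K(a)=\sum_{x\ne0}\zeta^{\Tr(x^{-1}+ax)}$, the sum equals $|B|\,K(1,f;A)$ with $f(x)=\Tr(a_0x)$.\qed
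\end{pf}

For $|B|\ge\sqrt q$, Weil's bound and orthogonality give only the bound $q$ in Corollary~\ref{c:complete}.

\begin{rem}
The constants in Theorem~\ref{t:main} are effective, but $c$ is very small, and the proof gives nothing close to square-root cancellation. Also, the bound $R^s$ on the excluded prime factors is far larger than the bound $1/\delta$ forced by Example~\ref{ex:subfield}. We do not know whether $1/\delta$ suffices.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu, J. Zhang, Improved bounds for the sunflower lemma, Ann. of Math. 194 (2021) 795--815.

\bibitem{Bourgain} J. Bourgain, On the construction of affine extractors, Geom. Funct. Anal. 17 (2007) 33--57.

\bibitem{Bo-Ga} J. Bourgain, M.Z. Garaev, Sumsets of reciprocals in prime fields and multilinear Kloosterman sums, arXiv:1211.4184.

\bibitem{Brown} K.S. Brown, Cohomology of Groups, Graduate Texts in Mathematics 87, Springer, New York, 1982.

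\bibitem{chz} P. Charpin, T. Helleseth, V. Zinoviev, The divisibility modulo 24 of Kloosterman sums on $GF(2^m)$, $m$ odd, J. Combin. Theory Ser. A 114 (2007) 322--338.

\bibitem{CHLLTV} E. Chattopadhyay, P. Hatami, C.H. Lee, S. Lovett, A. Tal, E. Viola, Exponential correlation bounds for polynomials, arXiv:2609.28839.

\bibitem{Co-He} A. Conca, J. Herzog, Castelnuovo--Mumford regularity of products of ideals, Collect. Math. 54 (2003) 137--152.

\bibitem{De-Ga} M. DeVos, A. Gabizon, Simple affine extractors using dimension expansion, Electronic Colloquium on Computational Complexity, Report TR09-063, 2009.

\bibitem{Go-Qu} R. Gow, R. Quinlan, Galois theory and linear algebra, Linear Algebra Appl. 430 (2009) 1778--1789.

\bibitem{La-Wo} G. Lachaud, J. Wolfmann, The weights of the orthogonals of the extended quadratic binary Goppa codes, IEEE Trans. Inform. Theory 36 (1990) 686--692.

\bibitem{Ma-Sh} S. Macourt, I.E. Shparlinski, Double sums of Kloosterman sums in finite fields, arXiv:1903.10070.

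\bibitem{Moisio} M. Moisio, The divisibility modulo 24 of Kloosterman sums on $GF(2^m)$, $m$ even, Finite Fields Appl. 15 (2009) 174--184.

\bibitem{More} More on correlation bounds for polynomials, preprint, arXiv:2612.35847.

\bibitem{Ostafe} A. Ostafe, Polynomial values in affine subspaces of finite fields, arXiv:1410.1252.

\bibitem{Sa-Sh} W. Sawin, M. Shusterman, Short sums of trace functions over function fields and their applications, arXiv:2512.24080.

\bibitem{Sh-Zu} I.E. Shparlinski, A. Zumalac\'arregui, Sums of inverses in thin sets of finite fields, arXiv:1611.07647.

\bibitem{Smolensky} R. Smolensky, Algebraic methods in the theory of lower bounds for Boolean circuit complexity, in: Proc. 19th ACM Symposium on Theory of Computing, 1987, pp. 77--82.

\bibitem{Weil} A. Weil, On some exponential sums, Proc. Nat. Acad. Sci. U.S.A. 34 (1948) 204--207.

\end{thebibliography}

\end{document}
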